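\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\e}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Carleman estimates and Stabilization of Waves\\ for arbitrary mixed boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the wave equation in a bounded $C^1$ domain, with a Dirichlet condition on an arbitrary measurable part of the boundary and a bounded measurable Neumann feedback on the rest. We prove that either the energy is conserved, or all regular solutions decay logarithmically. The proof rests on a Carleman estimate which does not see the interface between the two conditions, and on propagation of smallness from boundary sets of positive measure. Null controllability of the heat equation follows for the same domains and partitions.
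\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General background}

A boundary feedback which meets every ray of geometric optics makes waves decay exponentially \cite{BLR}. Without a geometric condition one expects logarithmic decay of regular solutions. This was proved by Lebeau \cite{Le} for interior damping, and by Lebeau and Robbiano \cite{LR2} for a smooth feedback $\p_\nu u=-a\p_tu$ on a smooth boundary. Fu \cite{Fu1,Fu2} weakened the smoothness assumptions and treated conditions of Robin type.

The problem is harder when the feedback region touches a Dirichlet region. Cornilleau and Robbiano \cite{CR} obtained logarithmic decay for this Zaremba problem under three hypotheses: the boundary and the interface $\Gamma$ between the two regions are smooth, $a$ is H\"older continuous of exponent larger than $1/2$, and $a$ tends to $0$ at $\Gamma$. They indicate that any positive exponent should suffice. Their Carleman estimate uses a Wiener--Hopf factorization along $\Gamma$ and requires a weight with almost normal gradient. Their later paper \cite{CR2}, on exponential decay with interior damping, also assumes a smooth interface.

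Rough data have mostly been studied under a single boundary condition. For interior damping, see Burq and Moyano \cite{BM} and Le Balc'h and Thabouti \cite{LT}. Propagation of smallness from boundary sets of positive measure is known in $C^{1,1}$ domains for the Dirichlet or the Neumann condition, by Burq and Zuily \cite{BZ}; Chen, Liu and Liu \cite{CLL} deduced boundary spectral inequalities. In $C^1$ domains, Tolsa \cite{To} proved the corresponding uniqueness theorem for the Dirichlet condition. For the Neumann condition below $C^{1,1}$, see the planar results of Cai, Zhu and Zhuge \cite{CZZ}. Without any boundary condition, uniqueness from sets of positive measure fails \cite{BW}.

Here we remove the hypotheses of \cite{CR} on the interface and on the feedback, and we lower the regularity of the boundary to $C^1$. What remains is a necessary and sufficient condition for decay.

\subsection{Stabilization of Waves}

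Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with $C^1$ boundary. Let $\p\Omega=\p\Omega_D\sqcup\p\Omega_N$ be any measurable partition, and let $a\in L^\infty(\p\Omega_N)$ be non-negative. The system is
\begin{equation}\label{wave}
\left\{\begin{array}{ll}
(\p_t^2-\Delta)u=0&\text{in }\Omega\times\R^+,\\
u=0&\text{on }\p\Omega_D\times\R^+,\\
\p_\nu u+a\,\p_tu=0&\text{on }\p\Omega_N\times\R^+,\\
(u,\p_tu)_{|t=0}=(u_0,u_1)&\text{in }\Omega,
\end{array}\right.
\end{equation}
and its energy is $E(u,t)=\frac12\int_\Omega|\p_tu|^2+|\nabla u|^2$. Put
\[V=\{w\in H^1(\Omega);\ w=0\text{ a.e. on }\p\Omega_D\}.\]
Let $\dot V$ be $V$ if $1\notin V$ and $V/\C$ otherwise, with norm $\|\nabla w\|_{L^2}$, and let $H=\dot V\times L^2(\Omega)$. For $u,w\in H^1$ with $\Delta u\in L^2$, the number
\begin{equation}\label{green}
\langle\p_\nu u,w\rangle=\int\big(\Delta u\,\bar w+\nabla u\cdot\nabla\bar w\big)
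\end{equation}
depends on $w$ only through its trace. The generator of \eqref{wave} is $\A(u_0,u_1)=(u_1,\Delta u_0)$, with domain
\[\mathcal D(\A)=\Big\{(u_0,u_1)\in\dot V\times V;\ \Delta u_0\in L^2,\ \ \langle\p_\nu u_0,w\rangle+\int_{\p\Omega_N}au_1\bar w=0\ \ \forall w\in V\Big\}.\]
The feedback has an effect only if
\begin{equation}\label{active}
\text{there is }\psi\in V\text{ such that }a\psi\ne0\text{ in }L^2(\p\Omega_N).
\end{equation}
When $\p\Omega_N$ is open up to a null set, as in \cite{CR}, this just means $a\ne0$.

\begin{proposition}\label{spectral}
Under \eqref{active}, the operator $\A$ has no spectrum on $i\R$, and there is $C>0$ such that
\[\forall\lambda\in\R,\qquad\|(\A-i\lambda)^{-1}\|_{H\to H}\le Ce^{C|\lambda|}.\]
\end{proposition}

\begin{theorem}\label{decay}
If \eqref{active} holds, then for each integer $k\ge1$ there is $C_k$ such that the solution of \eqref{wave} with data in $\mathcal D(\A^k)$ satisfies
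\[\forall t\ge0,\qquad E(u,t)^{1/2}\le\frac{C_k}{\log(2+t)^k}\,\|(u_0,u_1)\|_{\mathcal D(\A^k)}.\]
If \eqref{active} fails, the energy of every solution is constant.
\end{theorem}

The rate cannot be improved in general (see Section \ref{comments}). As in \cite{LR2,CR}, we go through an interpolation inequality with one more variable. However, we do not carry the feedback into the lifted problem. It is treated as a source term, and this is why $a$ needs neither regularity nor smallness.

Let $Y_j=(-j,j)\times\Omega$, with points $(s,y)$, and let $\mathcal V$ be the space of $v\in H^1(Y_2)$ such that $v(s,\cdot)\in V$ for a.e.\ $s$. We consider the functions $v\in\mathcal V$ such that
\begin{equation}\label{lifted}
\int_{Y_2}\nabla v\cdot\nabla\bar w=0\quad\text{for all }w\in\mathcal V\text{ vanishing near }s=\pm2.
\end{equation}

\begin{proposition}\label{interpolation}
Let $\psi\in V$ and let $\Sigma\subset\p\Omega$ be a set of positive measure on which $|\psi|\ge1$. There are $C>0$ and $\theta\in(0,1)$ such that all solutions of \eqref{lifted} satisfy
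\[\|v\|_{L^2(Y_1)}\le C\|v\|_{L^2((-2,2)\times\Sigma)}^\theta\|v\|_{L^2(Y_2)}^{1-\theta}.\]
The same holds with $(-2,2)\times\Sigma$ replaced by any non-empty open subset of $Y_2$.
\end{proposition}

\subsection{Carleman estimates for mixed boundary conditions}

\subsubsection{Notations}
Let $X\subset\R^n$, $n\ge2$, be a Lipschitz open set. In this subsection and in Section \ref{s2}, gradients, Hessians, Laplacians, normals and measures refer to a smooth Riemannian metric $g$ on $\R^n$. We write $\|\cdot\|$ for the norm of $L^2(X)$. For $\tau\ge1$ we put
\[|w|_{1/2}^2=\inf\big\{\|\nabla W\|^2+\tau^2\|W\|^2;\ W\in H^1(X),\ W_{|\p X}=w\big\},\]
and $|\cdot|_{-1/2}$ is the dual norm. The weight $\varphi$ is smooth and real. H\"ormander's condition at a point reads
\begin{equation}\label{H}
\nabla\varphi\ne0,\qquad\nabla^2\varphi(\xi,\xi)+\nabla^2\varphi(\nabla\varphi,\nabla\varphi)>0\quad\text{if }\xi\perp\nabla\varphi\text{ and }|\xi|=|\nabla\varphi|.
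\end{equation}
The boundary condition will enter only through the weighted flux
\[\B(u)=\Re\langle\p_\nu u,e^{2\tau\varphi}u\rangle.\]

\subsubsection{Carleman estimate}

\begin{theorem}\label{carleman}
Let $X$ be bounded with $C^1$ boundary and let $K\subset\overline X$ be compact. Assume \eqref{H} on $K$, and $\p_\nu\varphi<0$ on $K\cap\p X$. There are $C,\tau_0$ such that, for $\tau\ge\tau_0$ and all $u\in H^1(X)$ supported in $K$ with $\Delta u\in L^2(X)$,
\begin{multline}\label{main}
\tau^3\|e^{\tau\varphi}u\|^2+\tau\|e^{\tau\varphi}\nabla u\|^2+\tau^2|e^{\tau\varphi}u|_{1/2}^2+\tau^2|e^{\tau\varphi}\p_\nu u|_{-1/2}^2\\
\le C\big(\|e^{\tau\varphi}\Delta u\|^2+\tau^2\max(\B(u),0)\big).
\end{multline}
Moreover, let $D\subset\p X$ be any measurable set, $f_0\in H^{1/2}(\p X)$ and $f_1\in H^{-1/2}(\p X)$. If $u=f_0$ a.e.\ on $D$, and $\p_\nu u-f_1$ annihilates the traces vanishing a.e.\ on $D$, then $\max(\B(u),0)$ may be replaced by $|e^{\tau\varphi}f_0|_{1/2}^2+|e^{\tau\varphi}f_1|_{-1/2}^2$.
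\end{theorem}

\begin{remark}
Take a flat piece of boundary, $D=\{x_1>0\}$ and $h=1/\tau$, and multiply \eqref{main} by $h^3$. Lower order terms are absorbed by the left side, and one recovers \cite[Theorem 2]{CR} with the same powers of $h$. The restriction $|\p_{x'}\varphi(0)|\le\eps\p_{x_n}\varphi(0)$ made there is not needed. The constants do not depend on $D$.
\end{remark}

Section \ref{s2} proves Theorem \ref{carleman}. Section \ref{s3} deduces a three-ball inequality with almost optimal exponent, then Proposition \ref{interpolation} and Theorem \ref{decay}. Section \ref{comments} discusses sharpness, rougher data and the heat equation. A Fourier computation is left to the appendix.

\section{Proof of Theorem \ref{carleman}}\label{s2}

We need a version which is uniform over Lipschitz boundaries of small slope. An \emph{$\eps$-graph} is a set $X=\{x_n>\gamma(x')\}$, where $\gamma:\R^{n-1}\to\R$ satisfies $\gamma(0)=0$ and $\Lip\gamma\le\eps$. Put
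\[\e(u)=e^{2\tau\varphi}\big(|\nabla u|^2+\tau^2|u|^2\big),\qquad
\I(u)=\int_X\Big(\tau+\frac{\tau^2}{(1+\tau\dist(x,\p X))^3}\Big)\e(u).\]

\begin{proposition}\label{graph}
Let $K\subset\R^n$ be compact and let $\varphi$ be smooth near $K$. Assume \eqref{H} on $K$, and $\nabla\varphi\cdot\nabla x_n>0$ on $K\cap\{x_n=0\}$. There are $\eps,c,C,\tau_0>0$ such that
\begin{equation}\label{local}
c\,\I(u)\le C\|e^{\tau\varphi}\Delta u\|^2+\tau^2\B(u)
\end{equation}
for every $\eps$-graph $X$, every $\tau\ge\tau_0$, and every $u\in H^1(X)$ supported in $K$ with $\Delta u\in L^2(X)$.
\end{proposition}

\noindent\textbf{Localization.} For smooth real $\chi$,
\begin{equation}\label{product}
\B(\chi u)=\Re\langle\p_\nu u,\chi^2e^{2\tau\varphi}u\rangle+\int_{\p X}\chi\,\p_\nu\chi\,e^{2\tau\varphi}|u|^2.
\end{equation}
If $\sum\chi_j^2=1$ near $K$, we therefore have $\sum\B(\chi_ju)=\B(u)$. Also $\I(u)\le C\sum\I(\chi_ju)$ and $\|e^{\tau\varphi}[\Delta,\chi_j]u\|^2\le C\tau^{-1}\I(u)$. So it suffices to prove \eqref{local} near each point of $K$.

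A small ball around a point with $x_n\ne0$ stays away from $\p X$ when $\eps$ is small. There $\B(u)=0$ and \eqref{local} is H\"ormander's estimate \cite[Theorem 8.3.1]{Ho}. For a point with $x_n=0$, an affine change of variables preserving $\{x_n>0\}$ brings us to the following situation:
\begin{gather*}
g(0)=I,\qquad\eqref{H}\text{ holds at }0,\qquad\zeta=\nabla\varphi(0)\text{ satisfies }\zeta_n>0,\\
X=\{x_n>\gamma(x')\},\qquad|\gamma(0)|+\Lip\gamma\le\eps,\qquad\operatorname{supp}u\subset B(0,\eps).
\end{gather*}
We prove \eqref{local} in this situation for $\eps$ small. The constants $c,C$ below are independent of $\eps,\gamma,\tau$.

\medskip\noindent\textbf{Flattening.} Let $\varrho_r$ be a standard mollifier on $\R^{n-1}$. We use the classical map
\[\Lambda(y)=\big(y',\,y_n+(\varrho_{y_n}*\gamma)(y')\big),\qquad y_n>0.\]
The derivatives of order $k\ge1$ of $(\varrho_{y_n}*\gamma)(y')$ are $O(\eps y_n^{1-k})$. Hence $\Lambda$ is a smooth bi-Lipschitz diffeomorphism from $\R^n_+$ onto $X$, with $D\Lambda=I+O(\eps)$. The last component $\delta$ of $\Lambda^{-1}$ is comparable to $\dist(\cdot,\p X)$, and
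\[|d\delta-dx_n|\le C\eps,\qquad|\p^k\delta|\le C\eps\delta^{1-k}\quad(2\le k\le4).\]
Put $t=\tau\delta$ and $\omega=\tau+\tau^2(1+t)^{-3}$. Then $\I(u)$ is comparable to $\int\omega\,\e(u)$, and $\omega\le2\tau^2$, $|\nabla\omega|\le C\tau\omega$.

\subsection{Estimates in zone $t>T$}

We add to the weight a bounded convex function of $t$. Its convexity dominates the curvature of the level sets of $\delta$, and it produces the second term of $\omega$.

\begin{lemma}\label{inner}
There is $T\ge1$ such that, for $\eps$ small and $\tau$ large, every $u\in H^2$ with compact support in $B(0,\eps)\cap\{t>T\}$ satisfies
\[\int\omega\,\e(u)\le C\|e^{\tau\varphi}\Delta u\|^2.\]
\end{lemma}

\begin{proof}
Let $\mu$ be slightly less than the least eigenvalue of the form $\nabla^2\varphi(0)$ on $\zeta^\perp$. By \eqref{H} and continuity, there are $c,L>0$ such that, for $x$ near $0$, $q$ near $\zeta$ and all $\xi$,
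\begin{equation}\label{convex}
\nabla^2\varphi(q,q)\ge(c-\mu)|q|^2,\qquad\nabla^2\varphi(\xi,\xi)\ge\mu|\xi|^2-L(q\cdot\xi)^2.
\end{equation}
Let $\Phi=\tau\varphi+1/t$ and $\kappa=\eps+T^{-2}$. On $B(0,\eps)\cap\{t>T\}$, for $\tau\ge T$, we have
\begin{gather*}
\tau^{-1}\nabla\Phi=\nabla\varphi-t^{-2}\nabla\delta=\zeta+O(\kappa),\\
\nabla^2\Phi=\tau\nabla^2\varphi+2\tau^2t^{-3}d\delta\otimes d\delta+O(\kappa\omega),\\
|\Delta\Phi|\le C\omega,\qquad|\Delta^2\Phi|\le C(\tau+\tau^4t^{-5})\le C\kappa\tau^2\omega.
\end{gather*}
In particular $\nabla\Phi\cdot\nabla\delta\ge c\tau$ for small $\kappa$, because $\zeta_n>0$.

Put $v=e^\Phi u$. Then $e^\Phi\Delta u=S_+v+S_-v$, where $S_+=\Delta+|\nabla\Phi|^2$ is symmetric and $S_-=-2\nabla\Phi\cdot\nabla-\Delta\Phi$ is antisymmetric. Integration by parts gives
\begin{gather*}
\|e^\Phi\Delta u\|^2=\|S_+v\|^2+\|S_-v\|^2+Q,\\
Q=\int4\nabla^2\Phi(\nabla v,\nabla\bar v)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|v|^2.
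\end{gather*}
Using \eqref{convex} with $q=\tau^{-1}\nabla\Phi$, we find
\begin{multline*}
Q\ge c\tau^2\int\omega|v|^2+4\mu\tau\int\big(|\nabla v|^2-|\nabla\Phi|^2|v|^2\big)\\
-\frac{4L}\tau\|\nabla\Phi\cdot\nabla v\|^2-C\kappa\int\omega\big(|\nabla v|^2+\tau^2|v|^2\big).
\end{multline*}
The second term equals $-4\mu\tau\Re(S_+v,v)$, so it is at least $-\frac12\|S_+v\|^2-C\tau^2\|v\|^2$. The third is at least $-C\tau^{-1}\|S_-v\|^2-C\tau\int\omega|v|^2$. Next, integrating $\omega\bar v\,S_+v$ by parts gives
\[\int\omega|\nabla v|^2\le C\|S_+v\|^2+C\tau^2\int\omega|v|^2.\]
For $\kappa$ small and $\tau$ large, these bounds yield $\int\omega(|\nabla v|^2+\tau^2|v|^2)\le C\|e^\Phi\Delta u\|^2$. Since $|\Phi-\tau\varphi|\le1$ and $|\nabla\Phi|\le C\tau$, the lemma follows.
\end{proof}

We now fix $T$. Let $\chi$ vanish near $[0,T]$ and equal $1$ on $[2T,\infty)$. If $u\in H^1(X)$ and $\Delta u\in L^2$, interior regularity allows us to apply Lemma \ref{inner} to $\chi(t)u$. The derivatives of $\chi(t)$ of orders one and two are $O(\tau)$ and $O(\tau^2)$. Therefore
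\begin{equation}\label{zone1}
\I(u)\le C\|e^{\tau\varphi}\Delta u\|^2+C\tau^2\int_{t<2T}\e(u).
\end{equation}

\subsection{Estimates in zone $t<2T$}

\begin{lemma}\label{layer}
There are $c,C>0$ such that, for each $M\ge2T$ and all $\eps$ small enough depending on $M$,
\[c\int_{t<2T}\e(u)\le C\tau^{-2}\|e^{\tau\varphi}\Delta u\|^2+Ce^{-\zeta_nM}\int_{M<t<2M}\e(u)+\B(u).\]
\end{lemma}

\begin{proof}
Use the variables $y\in\R^n_+$ given by $x=\Lambda(y/\tau)$, so that $t=y_n$, and write $U(y)=u(x)$. The Dirichlet form of $g$ becomes $\tau^{2-n}\int G\nabla U\cdot\nabla\bar W\,dy$, and $\dv(G\nabla U)=f$ with $|f(y)|\le C\tau^{-2}|\Delta u(x)|$. Put $h(y)=\tau\varphi(x)-\zeta_ny_n$ and $\zeta'=(\zeta_1,\dots,\zeta_{n-1},0)$. On the support of $U$,
\[G=I+O(\eps),\qquad\nabla h=\zeta'+O(\eps).\]
Let $\chi_M(y_n)$ equal $1$ for $y_n\le M$ and $0$ for $y_n\ge2M$, with $|\chi_M|,|\chi_M'|\le1$. Define
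\[v=\chi_Me^hU,\qquad Z=\chi_Me^hG\nabla U.\]
Then
\begin{multline*}
|\nabla v-\zeta'v-Z|+|\dv Z-\zeta'\cdot Z|\\
\le C\eps(|v|+|Z|)+e^h|f|+C\,1_{\{M<y_n<2M\}}e^h(|U|+|\nabla U|).
\end{multline*}
Since $\chi_M^2e^{2h}=e^{2\tau\varphi}$ on the boundary, \eqref{green} gives
\[\Re\int\big(\dv Z\,\bar v+Z\cdot\nabla\bar v\big)dy=\tau^{n-2}\B(u).\]
Apply Lemma \ref{flat} of the appendix with $\beta=\zeta_n/4$. The term $C\eps(|v|+|Z|)$ is absorbed if $\eps e^{2\beta M}$ is small. For the other two terms we use $e^{2\beta y_n+2h}\le e^{-\zeta_ny_n}e^{2\tau\varphi}$. On $\{y_n<2T\}$, the quantity $|v|^2+|Z|^2$ is comparable to $e^{2\tau\varphi}(|U|^2+|\nabla U|^2)$. It remains to multiply by $\tau^{2-n}$ and return to the variables $x$.
\end{proof}

\subsection{End of the proof}

We have $\tau^2\int_{M<t<2M}\e(u)\le CM^3\I(u)$. Hence \eqref{zone1} and Lemma \ref{layer} give
\[c\,\I(u)\le C\|e^{\tau\varphi}\Delta u\|^2+CM^3e^{-\zeta_nM}\I(u)+\tau^2\B(u).\]
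Choosing $M$ large and then $\eps$ small proves Proposition \ref{graph}.

Now let $X$ be as in Theorem \ref{carleman}. Move a point of $K\cap\p X$ to $0$ by a rigid motion, with tangent plane $\{x_n=0\}$ and $X$ above it. Proposition \ref{graph} applies to a small closed ball around $0$ and provides $\eps$. In a smaller ball, $X$ coincides with an $\eps$-graph. By localization, \eqref{local} holds in $X$.

This controls the first two terms of \eqref{main}. For the traces, let $\chi=\max(1-\tau\dist(x,\p X),0)$. The extension $\chi e^{\tau\varphi}u$ shows that $\tau^2|e^{\tau\varphi}u|_{1/2}^2\le C\I(u)$. Taking $w=\chi e^{\tau\varphi}W$ in \eqref{green}, with $W\in H^1(X)$ arbitrary, gives
\[\tau^2|e^{\tau\varphi}\p_\nu u|_{-1/2}^2\le C\I(u)+C\|e^{\tau\varphi}\Delta u\|^2.\]
This proves \eqref{main}. Finally, under the mixed condition,
\[\B(u)=\Re\langle\p_\nu u,e^{2\tau\varphi}f_0\rangle+\Re\langle f_1,e^{2\tau\varphi}(u-f_0)\rangle,\]
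and the last assertion follows from Young's inequality.\qed

\section{Proof of Theorem \ref{decay}}\label{s3}

From now on the metric is Euclidean. We shall use the classical stability estimate for the Cauchy problem (\cite[Lemma 4.3]{Li}; see also \cite{ARRV}). There are $C$ and $\alpha\in(0,1)$, depending only on $n$, such that
\begin{equation}\label{cauchy}
\|u\|_{L^2(\frac12B^+)}\le C\big(\|u\|_{H^1(B')}+\|\p_{x_n}u\|_{L^2(B')}\big)^\alpha\|u\|_{L^2(B^+)}^{1-\alpha}
\end{equation}
whenever $u$ is harmonic in the unit half-ball $B^+$ and smooth up to its flat face $B'$.

\subsection{Three-ball inequalities}

Let $X$ be an $\eps$-graph and $B$ a ball. We call $u\in H^1(X\cap B)$ \emph{admissible in $B$} if it is harmonic in $X\cap B$ and
\begin{equation}\label{adm}
\Re\int_X\nabla u\cdot\nabla(\chi\bar u)\le0\quad\text{for all }\chi\in C_c^\infty(B),\ \chi\ge0.
\end{equation}
Replacing $\chi$ by $\chi^2$ gives Caccioppoli's inequality $\|\chi\nabla u\|\le2\|u\nabla\chi\|$ up to the boundary. These notions are invariant under dilations and under moving the origin along $\p X$. Put
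\[m(x,r)=\|u\|_{L^2(X\cap B(x,r))}.\]

\begin{lemma}\label{three}
Let $x_*=\ell e_n$ with $\ell\ge0$, let $0<r_1<r_2<r_3$, and let $0<\theta<\log(r_3/r_2)/\log(r_3/r_1)$. There are $\eps,C>0$ such that, for every $\eps$-graph and every $u$ admissible in $B(x_*,r_3)$,
\[m(x_*,r_2)\le C\,m(x_*,r_1)^\theta\,m(x_*,r_3)^{1-\theta}.\]
\end{lemma}

\begin{proof}
The case $\ell=0$ follows from the case of a small $\ell>0$, with radii $r_1-\ell$, $r_2+\ell$, $r_3-\ell$. So let $\ell>0$, and write $r=|x-x_*|$ and $m_j=m(x_*,r_j)$.

Take $\varphi=r^{-\kappa}$ with $\kappa>0$. The eigenvalues of its Hessian are $\kappa(\kappa+1)r^{-\kappa-2}$ in the radial direction and $-\kappa r^{-\kappa-2}$ in the others, so \eqref{H} holds. On $\{x_n=0\}$ we have $\p_{x_n}\varphi=\kappa\ell r^{-\kappa-2}>0$.

For small $\sigma>0$, let $\chi$ be supported in $K=\{r_1-2\sigma\le r\le r_3-\sigma\}$ and equal to $1$ for $r_1-\sigma\le r\le r_3-2\sigma$. Apply Proposition \ref{graph} to $\chi u$. By \eqref{adm}, the first term on the right of \eqref{product} is non-positive. The second term and $\Delta(\chi u)$ are supported in the two shells where $\nabla\chi\ne0$. We bound them by the trace and Caccioppoli inequalities and obtain, for $\tau\ge\tau_0$,
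\begin{gather*}
m_2\le C\big(e^{\alpha_1\tau}m_1+e^{-\alpha_2\tau}m_3\big),\\
\alpha_1=(r_1-2\sigma)^{-\kappa}-r_2^{-\kappa},\qquad\alpha_2=r_2^{-\kappa}-(r_3-2\sigma)^{-\kappa}.
\end{gather*}
Since $m_2\le m_3$, this extends to all $\tau\ge0$. Optimizing in $\tau$ gives the inequality with exponent $\alpha_2/(\alpha_1+\alpha_2)$. This exponent exceeds $\theta$ for small $\kappa$ and $\sigma$, and it may be lowered since $m_1\le m_3$.
\end{proof}

Let $R=16n$. For $u\not\equiv0$ and $x\in\p X$, define the doubling index
\[N(x,r)=\log\frac{m(x,Rr)}{m(x,r)}\ge0.\]
Lemma \ref{three} with $\ell=0$, radii $1,R,R^2$ and $\theta$ close to $1/2$ gives $N(x,r/R)\le\frac{1-\theta}\theta N(x,r)+C$. We iterate this. Given an integer $J$ and $\eta\in(0,1)$, there are $\eps,C$ such that
\begin{equation}\label{mono}
N(x,R^{-j}r)\le(1+\eta)N(x,r)+C\qquad(0\le j\le J)
\end{equation}
whenever $X$ is an $\eps$-graph and $u$ is admissible in $B(x,Rr)$.

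\subsection{Proof of Proposition \ref{interpolation}}

\paragraph{Decay of the doubling index on average.}
The scheme of this paragraph comes from Logunov's hyperplane lemma \cite{Lo} and from its use at the boundary, under the Dirichlet condition, in \cite{To,LMNN}. The new input is \eqref{mono}.

With $\alpha$ from \eqref{cauchy}, fix $J$ such that $\alpha(J-1)\ge20$. Put $A=R^J$ and $\eta=A^{1-n}/4$, and fix $\eps\le1/A$ such that \eqref{mono} holds. All these numbers depend only on $n$.

We identify subsets of $\R^{n-1}$ with the parts of $\p X$ above them. Let $Q_0$ be the cube of side $1/n$ centered at $0$; as a subset of $\p X$, it lies in $B(0,1/2)$. Divide it successively into cubes of side $A^{-k}/n$, which form generation $k$. Each cube has $A^{n-1}$ children. Let $u\not\equiv0$ be admissible in $B(0,2R)$. For $Q$ of generation $k$, put
\[N(Q)=\sup_{x\in Q}N(x,A^{-k}),\]
and let $N_k$ be the function equal to $N(Q)$ on each such $Q$.

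\begin{lemma}\label{average}
There are $q\in(0,1)$ and $C$, depending only on $n$, such that the mean of $N_k$ over $Q_0$ is at most $q^kN(Q_0)+C$.
\end{lemma}

\begin{proof}
We claim that if $N=N(Q)$ exceeds a dimensional constant, then some child $Q'$ of $Q$ has $N(Q')\le N/2$. After a translation and a dilation, we may assume $Q=Q_0$ and $m(0,R)=1$.

Suppose that each child contains a point $x$ with $N(x,1/A)>N/2$. By \eqref{mono}, $N(x,R^{-j})\ge N/5$ for $0\le j\le J$ when $N$ is large. Summing over $1\le j\le J-1$ and using $m(x,1)\le1$, we get
\[m(x,R/A)\le\sigma:=e^{-(J-1)N/5}.\]
The balls $B(x,R/A)$ cover the slab $S=\{y'\in Q_0,\ |y_n|\le2/A\}$, so $\|u\|_{L^2(X\cap S)}\le C\sigma$.

Since $|\gamma|\le1/(2A)$ on $Q_0$, the disc $\{|y'|\le1/(4n),\ y_n=1/A\}$ lies in $X\cap S$ together with its $1/(4A)$-neighborhood. By interior estimates, $|u|+|\nabla u|\le C\sigma$ on this disc. Apply \eqref{cauchy} to the half-ball above it. The slab and the half-ball of half the radius cover $X\cap B(0,1/R)$. Hence
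\[m(0,1/R)\le C\sigma^\alpha\le Ce^{-4N}.\]
On the other hand, \eqref{mono} gives $-\log m(0,1/R)=N(0,1)+N(0,1/R)\le3N+C$. This is impossible for large $N$, and the claim follows.

By \eqref{mono}, every child satisfies $N(Q')\le(1+\eta)N(Q)+C$. For large $N(Q)$, the mean of $N(Q')$ over the children is therefore at most
\[\big(1+\eta-\tfrac12A^{1-n}\big)N(Q)+C=(1-\eta)N(Q)+C.\]
With a larger $C$ this holds for every $Q$. Take $q=1-\eta$ and iterate.
\end{proof}

\paragraph{Interpolation inequality from a set of positive measure.}
Fix an $\eps$-graph $X$, a function $\psi\in H^1(X\cap B(0,2R))$, and a set $F\subset Q_0$ of positive measure on which $|\psi|\ge1$. Let $\mathcal U$ be the set of functions $u$, admissible in $B(0,2R)$, such that
\begin{equation}\label{test}
\int_X\nabla u\cdot\nabla(\chi\bar\psi)=0\quad\text{for all }\chi\in C_c^\infty(B(0,2R)).
\end{equation}
For almost every $x\in F$ we have, as $r\to0$,
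\begin{equation}\label{density}
r^{1-n}\big|(\p X\setminus F)\cap B(x,r)\big|\to0,\qquad r^{2-n}\int_{X\cap B(x,r)}|\nabla\psi|^2\to0.
\end{equation}
The first limit is Lebesgue's density theorem. The second holds outside a set of zero $(n-2)$-dimensional Hausdorff measure, because $|\nabla\psi|^2$ is integrable \cite[\S2.4.3]{EG}. By Egorov's theorem, applied along dyadic radii, both limits are uniform on a set $F'\subset F$ of positive measure.

The next lemma expresses that the Dirichlet part disappears when one blows up at points of $F'$.

\begin{lemma}\label{blowup}
For each $L>0$ there are $r_0,c>0$ such that, if $0\ne u\in\mathcal U$, $x\in F'$, $r\le r_0$ and $N(x,r)\le L$, then $\|u\|_{L^2(F)}\ge c\,m(x,r)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_j,x_j,r_j$ with $r_j\le1/j$ and $c=1/j$. Send $B(x_j,r_j)$ to the unit ball $B_1$ by a translation and a dilation. Denote the rescaled objects by $X_j,F_j,\psi_j,u_j$, and normalize $u_j$. Then
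\[\|u_j\|_{L^2(X_j\cap B_1)}=1,\qquad\|u_j\|_{L^2(X_j\cap B_R)}\le e^L,\qquad\|u_j\|_{L^2(F_j)}\to0.\]
The domains $X_j\cap B_3$ are uniformly Lipschitz, so the Sobolev, Poincar\'e and trace inequalities hold on them uniformly. By Caccioppoli's inequality, $u_j$ is bounded in $H^1(X_j\cap B_3)$, and hence in $L^2(\p X_j\cap B_3)$. The first limit in \eqref{density} then gives
\begin{equation}\label{trace0}
\|u_j\|_{L^1(\p X_j\cap B_3)}\to0.
\end{equation}
By the second limit, $\|\psi_j-c_j\|_{H^1(X_j\cap B_3)}\to0$ for some constants $c_j$. Taking traces on $F_j$, we see that $\liminf|c_j|\ge1$. For $\chi\in C_c^\infty(B_3)$, \eqref{test} now gives
\[\int_{X_j}\nabla u_j\cdot\nabla\chi=\int_{X_j}\nabla u_j\cdot\nabla\big(\chi(1-\bar\psi_j/\bar c_j)\big)\to0.\]
With \eqref{trace0} and Green's formula, this yields $\int_{X_j}u_j\Delta\chi\to0$.

The functions $1_{X_j}u_j$ are bounded in $BV(B_3)$ and in $L^p(B_3)$ for some $p>2$. So a subsequence converges in $L^2(B_3)$. The limit is harmonic and vanishes for $y_n<-|y'|$, hence it is zero. But its norm on $B_1$ is $1$.
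\end{proof}

\begin{lemma}\label{remez}
There are $C>0$ and $\theta\in(0,1)$ such that, for all $u\in\mathcal U$,
\[m(0,1/2)\le C\|u\|_{L^2(F)}^\theta\,m(0,2R)^{1-\theta}.\]
\end{lemma}

\begin{proof}
Assume $u\ne0$, and put $N_*=\log\big(m(0,2R)/m(0,1/2)\big)$. Then $N(Q_0)\le N_*$. For any integer $k\ge\max(N_*,1)$, Lemma \ref{average} bounds the mean over $Q_0$ of $N_k+k^{-1}\sum_{i<k}N_i$ by a dimensional constant. So there is $x\in F'$ with
\[N_k(x)+\frac1k\sum_{i<k}N_i(x)\le L,\]
where $L$ depends only on $n$ and on the measure of $F'$.

Let $r_0$ be given by Lemma \ref{blowup} for this $L$. Take the least $k\ge\max(N_*,1)$ with $A^{-k}\le r_0$, so that $k\le N_*+C$. By \eqref{mono},
\[\log\frac{m(x,1)}{m(x,A^{-k})}=\sum_{i<k}\sum_{j=1}^JN(x,R^{-j}A^{-i})\le C\sum_{i<k}(N_i(x)+1)\le Ck.\]
Since $N(x,A^{-k})\le L$ and $m(x,1)\ge m(0,1/2)$, Lemma \ref{blowup} gives
\[\|u\|_{L^2(F)}\ge c\,m(x,A^{-k})\ge c\,e^{-CN_*}m(0,1/2).\]
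This is the claim, with $\theta=1/(1+C)$.
\end{proof}

\paragraph{Propagation to the whole cylinder.}
Let $n=d+1$. Near any point of $(-2,2)\times\p\Omega$, a rigid motion and a large dilation make $Y_2$ coincide in $B(0,2R)$ with an $\eps$-graph, with $\eps$ as small as we wish. The space $\mathcal V$ is stable under multiplication by smooth functions, and it contains $\psi$. So in such coordinates the solutions of \eqref{lifted} are admissible and satisfy \eqref{test}.

Let $O(v)$ be the observed norm in Proposition \ref{interpolation}. We may restrict attention to solutions with $O(v)\le\|v\|_{L^2(Y_2)}$. Say that an open set $W\subset Y_2$ is \emph{controlled} if
\[\|v\|_{L^2(W)}\le C\,O(v)^\theta\|v\|_{L^2(Y_2)}^{1-\theta}\]
for some $C,\theta>0$ independent of $v$. Finite unions of controlled sets are controlled.

Some non-empty open set is controlled. This is clear for an interior observation. For a boundary observation, apply Lemma \ref{remez} around $(0,y_0)$, where $y_0$ is a density point of $\Sigma$.

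By the interior three-ball inequality and the connectedness of $Y_2$, every open set relatively compact in $Y_2$ is then controlled. Next, use Lemma \ref{three} with $\ell=1$ and radii $1/2,2,3$. The smallest ball is interior, and the middle one contains $0$. So each point of $[-1,1]\times\p\Omega$ has a controlled neighborhood in $Y_2$. By compactness, $Y_1$ is controlled.\qed

\subsection{End of the proof}

\subsubsection{Preliminary settings}

For $U=(u_0,u_1)\in\mathcal D(\A)$, we have
\begin{equation}\label{diss}
\Re(\A U,U)_H=-\int_{\p\Omega_N}a|u_1|^2.
\end{equation}
The equation $(1-\A)U=(f_0,f_1)$ amounts to $u_0=u_1+f_0$ in $\dot V$ and
\[\int_\Omega(\nabla u_1\cdot\nabla\bar w+u_1\bar w)+\int_{\p\Omega_N}au_1\bar w=\int_\Omega(f_1\bar w-\nabla f_0\cdot\nabla\bar w)\qquad(w\in V),\]
which the Lax--Milgram lemma solves. Thus $\A$ generates a contraction semigroup. If \eqref{active} fails, \eqref{diss} shows that the energy is constant.

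Let $(\phi_j)$ be an orthonormal basis of $L^2(\Omega)$ made of eigenfunctions of the Dirichlet form on $V$, with eigenvalues $\mu_j\ge0$. We give $V$ the $H^1$ norm and write $V'$ for its antidual. The following reduction to low frequencies is close to the one used in \cite{BM} for interior damping.

\begin{lemma}\label{hautus}
Let $\Sigma$ be as in Proposition \ref{interpolation}. For $u\in V$ and $\lambda\in\R$, define $f\in V'$ by $f(w)=\int_\Omega(\nabla u\cdot\nabla\bar w-\lambda^2u\bar w)$. Then
\[\|u\|_{H^1}\le Ce^{C|\lambda|}\big(\|f\|_{V'}+\|u\|_{L^2(\Sigma)}\big).\]
\end{lemma}

\begin{proof}
Assume $\lambda\ge0$ and write $u=\sum c_j\phi_j$. Then
\[\|f\|_{V'}^2=\sum\frac{(\mu_j-\lambda^2)^2}{1+\mu_j}|c_j|^2.\]
Let $u^\flat$ be the part of $u$ with $\sqrt{\mu_j}\le\lambda+1$. We have $\|u-u^\flat\|_{H^1}\le C(1+\lambda)\|f\|_{V'}$. The function
\[v(s,\cdot)=\sum_{\sqrt{\mu_j}\le\lambda+1}\cosh(s\sqrt{\mu_j})\,c_j\phi_j\]
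solves \eqref{lifted}, and
\[\|u^\flat\|_{L^2}\le\|v\|_{L^2(Y_1)},\qquad\|v\|_{L^2(Y_2)}\le Ce^{2\lambda}\|u^\flat\|_{L^2}.\]
In this range of frequencies and for $|s|\le2$, we have $|\cosh(s\sqrt{\mu_j})-\cosh(s\lambda)|\le Ce^{C\lambda}|\mu_j-\lambda^2|$. Consequently
\[\|v(s,\cdot)-\cosh(s\lambda)u\|_{H^1}\le Ce^{C\lambda}\|f\|_{V'}.\]
By the trace inequality, $\|v\|_{L^2((-2,2)\times\Sigma)}\le Ce^{C\lambda}(\|f\|_{V'}+\|u\|_{L^2(\Sigma)})$. Proposition \ref{interpolation} gives a bound of the same form for $\|u^\flat\|_{L^2}$. We conclude with $\|u^\flat\|_{H^1}\le(2+\lambda)\|u^\flat\|_{L^2}$.
\end{proof}

\subsubsection{Proofs of Proposition \ref{spectral} and Theorem \ref{decay}}

Assume \eqref{active}. After multiplying $\psi$ by a constant, there is a set $\Sigma\subset\p\Omega_N$ of positive measure on which $|\psi|\ge1$ and $a\ge c>0$.

Let $U=(u_0,u_1)\in\mathcal D(\A)$ and $(\A-i\lambda)U=F=(f_0,f_1)$. By \eqref{diss},
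\begin{equation}\label{small}
c\|u_1\|_{L^2(\Sigma)}^2\le\int_{\p\Omega_N}a|u_1|^2\le\|F\|_H\|U\|_H.
\end{equation}
We have $\nabla u_1=i\lambda\nabla u_0+\nabla f_0$ and, for $w\in V$,
\begin{equation}\label{weak}
\int_\Omega\nabla u_0\cdot\nabla\bar w=-\int_\Omega(f_1+i\lambda u_1)\bar w-\int_{\p\Omega_N}au_1\bar w.
\end{equation}
Therefore
\[\int_\Omega(\nabla u_1\cdot\nabla\bar w-\lambda^2u_1\bar w)=\int_\Omega(\nabla f_0\cdot\nabla\bar w-i\lambda f_1\bar w)-i\lambda\int_{\p\Omega_N}au_1\bar w.\]
Lemma \ref{hautus} and \eqref{small} give
\[\|u_1\|_{H^1}\le Ce^{C|\lambda|}\big(\|F\|_H+\|F\|_H^{1/2}\|U\|_H^{1/2}\big).\]
In \eqref{weak}, take for $w$ a representative of $u_0$ with $\|w\|_{H^1}\le C\|\nabla u_0\|_{L^2}$. This gives the same bound for $\|\nabla u_0\|_{L^2}$. By Young's inequality,
\[\|U\|_H\le Ce^{C|\lambda|}\|(\A-i\lambda)U\|_H\qquad(\lambda\in\R).\]
The open right half-plane lies in the resolvent set. A spectral point on $i\R$ would thus be a boundary point of the spectrum, hence an approximate eigenvalue, which the last inequality excludes. Proposition \ref{spectral} is proved.

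Finally, by the theorem of Burq and Batty--Duyckaerts \cite{Bu,BD}, a bounded semigroup whose generator has this resolvent bound satisfies
\[\|e^{t\A}(1-\A)^{-k}\|_{H\to H}\le C_k\log(2+t)^{-k}.\]
This is Theorem \ref{decay}.\qed

\section{Comments and further applications}\label{comments}

\paragraph{Optimality of the rate.}
The classical whispering gallery example applies. Let $\Omega=\{1<|x|<4\}\subset\R^2$, with the outer circle in $\p\Omega_D$ and the inner circle split in any way. Let $4\lambda_m\sim m$ be the first positive zero of the Bessel function $J_m$. The function $J_m(\lambda_mr)e^{im\vartheta}$ is exponentially small for $r\le2$, relative to its $L^2$ norm. Cutting it off there gives $U_m\in\mathcal D(\A^k)$ with
\[\|U_m\|_H=1,\qquad\|U_m\|_{\mathcal D(\A^k)}\le C\lambda_m^k,\qquad\|(\A-i\lambda_m)U_m\|_H\le Ce^{-c\lambda_m}.\]
Then $\|e^{t\A}U_m\|_H\ge1/2$ for $t\le e^{c\lambda_m}/(2C)$. So no uniform rate $o((\log t)^{-k})$ holds.

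\paragraph{Unbounded feedbacks.}
The boundedness of $a$ was used only through $\int a|w|^2\le C\|w\|_{H^1}^2$ for $w\in V$. By the trace theorem, Theorem \ref{decay} therefore holds for $a\in L^p(\p\Omega_N)$ with $p\ge d-1$ and $p>1$.

\paragraph{Rougher boundaries.}
In Section \ref{s3}, Lemma \ref{three} is used with two sets of parameters, both depending only on $d$. So Theorem \ref{decay} holds when $\Omega$ is locally the region above a Lipschitz graph of slope at most some $\eps_d>0$. We have not been able to prove or disprove it for Lipschitz domains of arbitrary slope.

\paragraph{Unique continuation.}
Take $\psi=1$ in Lemma \ref{remez}. An $H^1$ harmonic function in a connected $C^1$ domain, which satisfies the Neumann condition on an open part of the boundary and vanishes on a subset of positive measure of that part, is identically zero. This is the Neumann counterpart of Tolsa's theorem \cite{To}, and the lemma gives it with H\"older stability.

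\paragraph{Control of the heat equation.}
Let $\mathcal O\subset\Omega$ be open and non-empty. For every $C^1$ domain and every measurable partition,
\begin{equation}\label{LRineq}
\sum_{\mu_j\le\mu}|c_j|^2\le Ce^{C\sqrt\mu}\int_{\mathcal O}\Big|\sum_{\mu_j\le\mu}c_j\phi_j\Big|^2\qquad(\mu\ge0).
\end{equation}
Indeed, let $v=\sum_{\mu_j\le\mu}c_j\mu_j^{-1/2}\sinh(s\sqrt{\mu_j})\phi_j$, where the factor is read as $s$ if $\mu_j=0$. It solves \eqref{lifted}, it vanishes at $s=0$, and
\[\tfrac23\sum|c_j|^2\le\|v\|_{L^2(Y_1)}^2\le\|v\|_{L^2(Y_2)}^2\le Ce^{4\sqrt\mu}\sum|c_j|^2.\]
Apply \eqref{cauchy} on a half-ball with flat face in $\{0\}\times\mathcal O$, and then the second part of Proposition \ref{interpolation}. This gives \eqref{LRineq}.

By the Lebeau--Robbiano method \cite{LR1}, in the abstract form of \cite{Mi}, \eqref{LRineq} implies that the heat equation with these boundary conditions is null controllable from $\mathcal O$ in any positive time. This was sketched in \cite{CR} for a smooth boundary and a smooth interface. For the pure Dirichlet condition in $C^1$ domains, see \cite{AEWZ}.

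\appendix
\section{An estimate in the half-space}

\begin{lemma}\label{flat}
Let $\beta>0$ and $\zeta'\in\R^{n-1}\times\{0\}$. Let $v\in H^1(\R^n_+)$ and $Z\in L^2(\R^n_+;\C^n)$ have bounded support, with $\dv Z\in L^2$. Put
\[F=\nabla v-\zeta'v-Z,\qquad F_0=\dv Z-\zeta'\cdot Z.\]
Then, with $c,C>0$ depending only on $n,\beta,\zeta'$,
\[c\big(\|v\|^2+\|Z\|^2\big)\le C\big(\|e^{\beta y_n}F\|^2+\|e^{\beta y_n}F_0\|^2\big)+\Re\int\big(\dv Z\,\bar v+Z\cdot\nabla\bar v\big).\]
\end{lemma}

\begin{proof}
Take the unitary Fourier transform in $y'$ and write $t=y_n$. For almost every frequency $\xi$, the functions $w=\hat v(\xi,\cdot)$ and $z=\hat Z_n(\xi,\cdot)$ belong to $H^1(0,\infty)$ and have bounded support. Put
\[k=1+|\xi|,\qquad b=-\Re\big(z(0)\overline{w(0)}\big),\qquad\Theta=\int_0^\infty e^{2\beta t}\big(|\hat F|^2+|\hat F_0|^2\big)dt.\]
The last term in the lemma equals $\int b\,d\xi$. With norms now taken in $L^2(0,\infty)$, it suffices to prove
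\begin{equation}\label{goal}
c\big(\|w\|^2+\|\hat Z\|^2\big)\le C\Theta+b.
\end{equation}

Let $\eta=i\xi-\zeta'$, and choose $\rho$ with $\rho^2=-\eta\cdot\eta$ and $\Re\rho\ge0$. Since $(\Re\rho)^2\ge\Re(\rho^2)=|\xi|^2-|\zeta'|^2$, we have $|\rho|\le Ck$ and $\Re\rho+\beta\ge ck$. The tangential components satisfy $\hat Z_{\rm tan}=\eta w-\hat F_{\rm tan}$. For $p=z+\rho w$, we get
\begin{equation}\label{ode}
p'=\rho p+\big(\rho\hat F_n+\eta\cdot\hat F_{\rm tan}+\hat F_0\big),\qquad w'=-\rho w+p+\hat F_n.
\end{equation}

If $f\in H^1(0,\infty)$ has bounded support and $f'=\kappa f+h$ with $\Re\kappa>0$, integration of $(|f|^2)'$ gives
\begin{equation}\label{elem}
|f(0)|^2+\Re\kappa\,\|f\|^2\le\|h\|^2/\Re\kappa.
\end{equation}
Taking $f=e^{\beta t}p$ and $\kappa=\rho+\beta$, we obtain
\begin{equation}\label{pbound}
k^{-1}|p(0)|^2+\|e^{\beta t}p\|^2\le C\Theta.
\end{equation}
Note also that $b=\Re\rho\,|w(0)|^2-\Re(p(0)\overline{w(0)})$. We claim that
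\begin{equation}\label{two}
b\ge ck|w(0)|^2-C\Theta,\qquad k^2\|w\|^2\le Ck|w(0)|^2+C\Theta.
\end{equation}

If $\Re\rho\le\beta/2$, then $k\le C$. We apply \eqref{elem} to $f=e^{\beta t}w$ with $\kappa=\beta-\rho$, and find $|w(0)|^2+\|w\|^2\le C\Theta$. With \eqref{pbound}, this gives \eqref{two}.

If $\Re\rho>\beta/2$, then $\Re\rho\ge ck$, and the first inequality in \eqref{two} follows from \eqref{pbound}. The second follows from \eqref{pbound} and the identity
\[2\Re\rho\,\|w\|^2=|w(0)|^2+2\Re\int_0^\infty(p+\hat F_n)\bar w\,dt,\]
which comes from \eqref{ode}.

Finally, $z=p-\rho w$ and the formula for $\hat Z_{\rm tan}$ give $\|\hat Z\|^2\le C(k^2\|w\|^2+\Theta)$. Together with \eqref{two}, this proves \eqref{goal}.
\end{proof}

\end{document}
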